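\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{var}}
\newcommand{\Cov}{\mathrm{cov}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cell}{\mathcal{C}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\DN}{\nabla^N}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}

\title{Stretched Membranes and the Gaussian Free Field. Scaling Limits without Convexity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The height of a stretched crystalline membrane is predicted to fluctuate as a Gaussian free field whose stiffness is the tension. Realistic lattice models are vector-valued and non-convex, and Gaussian limits for such models have been obtained only in perturbative regimes. We prove the prediction for every finite-range, rotation invariant interaction with bounded Hessian and quadratic growth, at every temperature and for almost every boundary traction. In this generality, the limit is taken under a random normal load, which is sent to zero after the thermodynamic limit. For monotone central forces, convex or not, no load is needed. The proof shows that a Cram\'er--Rao lower bound, built on bending deformations, is asymptotically an equality.
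\end{abstract}

\tableofcontents

\section{Introduction}

Crystalline membranes, such as graphene sheets or polymerized networks, are modelled by particles that are indexed by a planar lattice and placed in $\R^3$. The energy depends on the relative positions of nearby particles and is invariant under rigid motions. When the membrane is stretched, its height is expected to behave on large scales as a Gaussian free field (GFF). A Ward identity for rotations further predicts that the stiffness of this field equals the tension, whatever the temperature and the microscopic forces \cite{GDLP}.

Such models are gradient Gibbs measures. For uniformly convex scalar potentials, convergence to the GFF is due to Naddaf and Spencer \cite{NS} and to Giacomin, Olla and Spohn \cite{GOS}. Removing convexity is a long-standing problem. It is made harder by the fact that non-convex models have phase transitions \cite{BK}. In the scalar case, Gaussian limits are known for Gaussian mixtures \cite{BS} and for certain small perturbations of convex potentials \cite{CD}. Recently, Buchholz, Cotar and Schweiger \cite{BCS} treated a wide class of even monotone potentials.

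In elasticity, non-convexity cannot be avoided, since a convex rotation invariant energy is minimal when all particles coincide. The free energy and the large deviations of vector-valued models have been studied at all temperatures by Koteck\'y and Luckhaus \cite{KL}. Gaussian fluctuations have been obtained by renormalization, at low temperature and for small deformations, by Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM} and by Hilger \cite{Hil}. To our knowledge, no scaling limit is available for general rotation invariant interactions outside such regimes.

Here we obtain the scaling limit of the height with no convexity, evenness or smallness assumption. It holds at every temperature, for almost every traction, and for membranes of any dimension $d\ge2$. The main result is Proposition~\ref{prop:main}. It concerns the normal component only. It also involves a random normal force of order $\eps/N$ per particle, where $N$ is the side of the membrane and $\eps\to0$ after $N\to\infty$. We do not know whether this force can always be omitted. Proposition~\ref{prop:mono} shows that it can for monotone central interactions.

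The argument compares two bounds on the variance. The lower one is the Cram\'er--Rao inequality, known in statistical mechanics as Bogoliubov's inequality \cite{Mer}. It can be read as Bessel's inequality for a score, so that equality forces the observable to coincide with its projection (see \cite[Section 5]{RGI} for independent variables). We use scores generated by bending the membrane, and a law of large numbers suffices to make them Gaussian. The upper bound is thermodynamic. Integrated twice with respect to the load, the variance gives a free energy, which rotation invariance determines to second order. The two bounds have the same constant. Hence the height is close to a score for most loads.

Section~\ref{sec:back} defines the model. Section~\ref{sec:free} introduces the tension and proves the laws of large numbers. Section~\ref{sec:score} is devoted to bending scores and to the lower bound. Section~\ref{sec:limit} contains the two limit theorems. Examples are given in Section~\ref{sec:ex} and open questions in Section~\ref{sec:further}.

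\section{Background on lattice membranes}\label{sec:back}

Fix $d\ge2$, an integer $R\ge1$ and an inverse temperature $\beta>0$. Let $\Cell=\{0,\dots,R\}^d$. The interaction is a function $U:(\R^{d+1})^{\Cell}\to\R$, and we assume throughout that:
\begin{itemize}
\item[(A1)] $U((Oq_z+b)_{z})=U((q_z)_{z})$ for all $O\in SO(d+1)$ and $b\in\R^{d+1}$;
\item[(A2)] $U$ is $C^2$, its Hessian is bounded, and $U(q)\ge c\sum_z|q_z-q_0|^2-C$.
\end{itemize}
The letters $c,C$ denote positive constants. Unless stated otherwise, they may depend on the model, the traction and the test functions, but not on $N$ or on the normal load.

For $N>R$, let $\Lambda_N=\{0,\dots,N-1\}^d$. For a box $B$, put $B^\circ=\{x:x+\Cell\subset B\}$. A configuration is a map $q:\Lambda_N\to\R^{d+1}$, considered modulo translations. Let $Dq_x$ be the matrix with columns $q_{x+e_i}-q_x$. Given a \emph{traction} $P\in\R^{(d+1)\times d}$, the energy is
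$$H_N(q)=\sum_{x\in\Lambda_N^\circ}\big[U((q_{x+z})_{z\in\Cell})-P:Dq_x\big],$$
where $:$ is the Frobenius product. The terms in $P$ telescope, and so represent forces pulling at the boundary. Let $Z_N(P)=\int e^{-\beta H_N}\prod_{x\ne0}dq_x$, with $q_0=0$. The Gibbs measure and the free energy are
$$\mu_N(dq)=Z_N(P)^{-1}e^{-\beta H_N(q)}dq,\qquad g_N(P)=\frac{\log Z_N(P)}{\beta N^d}.$$
We denote by $F_{x,z}$ the gradient, with respect to $q_{x+z}$, of the term of index $x$ in $H_N$. Then $\sum_zF_{x,z}=0$, and $S_x=\sum_zF_{x,z}\otimes z$ is the local stress minus $P$.

A function on $\Lambda_N$ is identified with the step function on $Q=[0,1)^d$ that is constant on the cubes $(x+Q)/N$. Functions on $\Lambda_N^\circ$, such as $S$ and $F_z=(F_{x,z})_x$, are extended by zero. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(Q)$, and $L^2_0$ for the subspace of functions with zero mean. Put
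$$\DN_z\eta_x=N(\eta_{x+z}-\eta_x)$$
if $x,x+z\in\Lambda_N$, and $0$ otherwise. Let $\DN\eta=(\DN_{e_i}\eta)_{i\le d}$. Then $\|\DN_z\eta\|\le C\|\DN\eta\|$ for $z\in\Cell$.

The normalized products $\chi_k(x)\propto\prod_i\cos(\pi k_i(x_i+\frac12)/N)$, $k\in\Lambda_N$, form an orthonormal basis of lattice functions. They satisfy
\begin{equation}\label{eq:cos}
\langle\DN\eta,\DN\chi_k\rangle=\lambda_k\langle\eta,\chi_k\rangle,\qquad
\lambda_k=4N^2\sum_i\sin^2\frac{\pi k_i}{2N}\ge4|k|^2.
\end{equation}
In particular $\|\eta\|\le\|\DN\eta\|$ when $\eta$ has zero mean. We set $\|\eta\|_{-1}^2=\sum_k(1+\lambda_k)^{-1}|\langle\eta,\chi_k\rangle|^2$.

Let $\En=1+N^{-d}\sum|q_x-q_y|^2$, the sum being over the nearest-neighbour edges of $\Lambda_N$. Translation invariance and (A2) give
$$c\,\En-C\le N^{-d}H_N\le C\En,\qquad \|F_z\|^2+\|S\|^2\le C\En.$$
Integrating along a spanning tree shows that $\int e^{-tN^d\En}dq\le e^{C(t)N^d}$ for $t>0$. Restricting to $|q_x|\le1$ gives a lower bound on $Z_N(P)$. Hence
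\begin{equation}\label{eq:apriori}
|g_N(P)|\le C(1+|P|^2),\qquad \int e^{cN^d\En}d\mu_N\le e^{CN^d},
\end{equation}
where the first constant does not depend on $P$.

Finally, we recall the integration by parts formula for scores. Consider a density proportional to $e^{-\beta\mathcal H}$ on a Euclidean space, where $\mathcal H$ is $C^2$, has a bounded Hessian and grows quadratically. Let $\xi$ be an affine divergence-free vector field, and let $\partial_\xi$ be the derivative along $\xi$. The \emph{score} of $\xi$ is $\partial_\xi\mathcal H$, and
\begin{equation}\label{eq:ibp}
\beta\,E[\Phi\,\partial_\xi\mathcal H]=E[\partial_\xi\Phi]
\end{equation}
for every $C^1$ function $\Phi$ such that $\Phi$ and $\nabla\Phi$ have polynomial growth.

\section{Free energy and laws of large numbers}\label{sec:free}

We start with a subadditivity estimate of a classical kind (see \cite{KL} for clamped boundary conditions).

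\begin{prop}[Cutting into blocks]\label{prop:cut}
Let $B_1,\dots,B_k\subset\Lambda_N$ be disjoint translates of $\Lambda_m$, with $m>R$, and let $\vartheta=1/m+1-km^d/N^d$. Let $\Phi_j\ge0$ be a function of the configuration in $B_j$, modulo translations. Then
$$Z_N(P)\int\prod_j\Phi_j\,d\mu_N\le e^{C\vartheta N^d}\prod_j\Big(Z_m(P)\int\Phi_j\,d\mu_m\Big).$$
Consequently, $g_N$ converges pointwise to a convex function $g$.
\end{prop}

\begin{proof}
Call a cell $x+\Cell\subset\Lambda_N$, or an edge of $\Lambda_N$, \emph{outer} if no $B_j$ contains it. There are at most $C\vartheta N^d$ outer cells, and every outer edge lies in one of them. By (A2), the outer cells contribute at least
$$c\sum_{\{x,y\}\text{ outer}}|q_x-q_y|^2-C\vartheta N^d$$
to $H_N$. Contract each $B_j$ to a point and choose a spanning tree of the resulting graph. It consists of at most $\vartheta N^d$ outer edges. The increments along these edges, together with the configurations of the blocks modulo translations, are coordinates with Jacobian one. Discarding the other outer edges and integrating over these increments gives the inequality.

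With $\Phi_j=1$ and $k=\lfloor N/m\rfloor^d$, we get $\limsup_Ng_N\le g_m+C/m$. Taking the lower limit in $m$ proves convergence. Each $g_N$ is convex, and therefore so is $g$.
\end{proof}

We apply this as follows. Fix $K$, and for $j\in\{0,\dots,K-1\}^d$ let $Q_j=(j+Q)/K$ and $B_j=mj+\Lambda_m$, where $m=\lfloor N/K\rfloor$. As $N\to\infty$, the indicator of $B_j^\circ$ tends to that of $Q_j$ in $L^2(Q)$, and
\begin{equation}\label{eq:blocks}
\int\prod_j\Phi_j\,d\mu_N\le e^{o(N^d)}\prod_j\int\Phi_j\,d\mu_m.
\end{equation}

\begin{defi}[Regular traction]
The traction $P$ is \emph{regular} if it has rank $d$ and $g$ is differentiable at $P$.
\end{defi}

Since $g$ is convex, Lebesgue-almost every traction is regular. From now on, we fix a regular $P$. We denote by $A=\nabla g(P)$ the macroscopic deformation, and by $n$ a unit vector with $P^\top n=0$.

\begin{prop}[Tension]\label{prop:tension}
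The matrix $A$ has range $n^\perp$, and $P=A\T$ for a symmetric positive definite $d\times d$ matrix $\T$, called the \emph{tension}. Moreover, for $M\in\R^d$,
\begin{equation}\label{eq:ward}
g(P+n\otimes M)-g(P)=\tfrac12M\cdot\T^{-1}M+o(|M|^2)\qquad(M\to0).
\end{equation}
The left-hand side lies between $0$ and $C|M|^2$ for all $M$.
\end{prop}

\begin{proof}
For a matrix $\Theta$, the constant vector field $\xi_x=\Theta x$ has score $Y=\sum_x\Theta:S_x$. Let $X=\sum_{x\in\Lambda_N^\circ}\Theta:Dq_x$. By \eqref{eq:ibp},
$$\beta\,\Cov(X,Y)=|\Lambda_N^\circ||\Theta|^2,\qquad \Var(Y)\le C|\Lambda_N^\circ||\Theta|^2.$$
Thus $\Var(X)\ge cN^d|\Theta|^2$, uniformly in the traction. So $g_N-c|\cdot|^2$ is convex, and in the limit
\begin{equation}\label{eq:strong}
g(P')\ge g(P)+A:(P'-P)+c|P'-P|^2.
\end{equation}

By (A1), $g(OP')=g(P')$ for all rotations $O$ and all $P'$. Differentiating in $O$ at $P'=P$ shows that $AP^\top$ is symmetric. Hence $PA^\top n=AP^\top n=0$, and $A^\top n=0$.

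Let $e\perp n$ be a unit vector. The half-turn in the plane spanned by $e$ and $n$ maps $P$ to $P-2e\otimes P^\top e$. Then \eqref{eq:strong} yields $e\cdot AP^\top e\ge2c|P^\top e|^2>0$. Therefore $A$ has range $n^\perp$, and $P=A\T$ for a unique $\T$. As $A\T A^\top=PA^\top$ is symmetric and positive definite on $n^\perp$, the matrix $\T$ is symmetric positive definite.

For $v\in\R^d$, let $b=A(A^\top A)^{-1}v$ and $\Omega(v)=n\otimes b-b\otimes n$. This antisymmetric matrix is linear in $v$, and
\begin{equation}\label{eq:Omega}
\Omega(v)A=n\otimes v,\qquad\Omega(v)P=n\otimes\T v.
\end{equation}
With $\Omega=\Omega(\T^{-1}M)$, rotation invariance gives
$$g(P+n\otimes M)=g\big(e^{-\Omega}(I+\Omega)P\big)=g\big(P-\tfrac12\Omega^2P+O(|M|^3)\big).$$
Since $-A:\Omega^2P=\Omega A:\Omega P=M\cdot\T^{-1}M$, differentiability at $P$ implies \eqref{eq:ward}. The last assertion follows from \eqref{eq:ward}, \eqref{eq:strong} and the quadratic bound in \eqref{eq:apriori}.
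\end{proof}

We now use as variable the rescaled displacement $w_x=(q_x-Ax)/N$, translated so as to have zero mean. Its normal component is $u=n\cdot w$. Notice that $\|w\|\le\|\DN w\|\le C\En^{1/2}$. For a \emph{normal load} $f\in L^2_0$, define
$$L_N(f)=\frac1{\beta N^d}\log\int e^{\beta N^d\langle f,u\rangle}d\mu_N,\qquad
d\mu_N^f=e^{\beta N^d(\langle f,u\rangle-L_N(f))}d\mu_N.$$
This amounts to a force of order $f/N$ on each particle. We write $E^f$ and $\Var^f$ for the expectation and the variance under $\mu_N^f$.

Let $\mathsf h=\beta(E^f\langle f,u\rangle-L_N(f))$ be the relative entropy of $\mu_N^f$ with respect to $\mu_N$, divided by $N^d$. We use the entropy inequality
\begin{equation}\label{eq:entropy}
E^f\Phi\le N^d\mathsf h+\log E^0e^{\Phi}.
\end{equation}
With \eqref{eq:apriori}, it gives $E^f\En\le C(1+\mathsf h)$. By convexity, $E^0\langle f,u\rangle\le L_N(f)\le E^f\langle f,u\rangle$, so that $\mathsf h\le C\|f\|(1+\mathsf h)^{1/2}$. It follows that
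\begin{equation}\label{eq:load}
\mathsf h\le C(\|f\|+\|f\|^2),\qquad E^f\En+|L_N(f)|\le C(1+\|f\|^2).
\end{equation}

\begin{defi}[Negligible variables]
A random variable $W$, depending on $N$ and possibly on $f$, is \emph{negligible} if
$$\lim_{\eps\to0}\ \limsup_{N\to\infty}\ \sup_{\|f\|\le\eps}E^f|W|=0.$$
\end{defi}

\begin{prop}[Laws of large numbers]\label{prop:lln}
For every matrix-valued $\gamma\in L^2(Q)$, the variables $\langle\gamma,S\rangle^2$ and $\langle\gamma,\DN w\rangle^2$ are negligible. So are $\|S\|_{-1}^2$ and $\|w\|^2$.
\end{prop}

\begin{proof}
By \eqref{eq:apriori}, there is $C_0$ such that $E^0\exp(cN^d(\En-C_0)_+)\le2$. Then \eqref{eq:entropy} gives
$$E^f[\En\,1_{\En>2C_0}]\le2E^f(\En-C_0)_+\le C(\mathsf h+N^{-d}).$$
It also gives $\mu_N^f(\mathcal A)\le(\mathsf h+N^{-d})/r$ for any event $\mathcal A$ with $\mu_N(\mathcal A)\le e^{-rN^d}$.

Let $W$ be $\langle\gamma,S\rangle$ or $\langle\gamma,\DN w\rangle$, so that $W^2\le C\|\gamma\|^2\En$. By the above and \eqref{eq:load}, it is enough to show that for each $t>0$ there is $r>0$ with
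\begin{equation}\label{eq:ld}
\mu_N(|W|>t,\ \En\le2C_0)\le e^{-rN^d}\quad\text{for large }N.
\end{equation}
By density and linearity, we may take $\gamma=\Theta1_{Q_j}$. On $\{\En\le2C_0\}$, the Cauchy--Schwarz inequality shows that $W$ is then within $o(1)$ of
$$N^{-d}\sum_{x\in B_j^\circ}\Theta:S_x\qquad\text{or}\qquad N^{-d}\sum_{x\in B_j^\circ}\Theta:(Dq_x-A).$$
By \eqref{eq:blocks}, it suffices to bound the tails of these sums under $\mu_m$.

The shift $q_x\mapsto q_x-\Theta x$ preserves Lebesgue measure and increases $H_m$ by at most $-\sum_x\Theta:S_x+Cm^d|\Theta|^2$. Hence
$$\int e^{\beta\sum_x\Theta:S_x}d\mu_m\le e^{Cm^d|\Theta|^2}.$$
For the second sum, as $m\to\infty$,
$$\frac1{\beta m^d}\log\int e^{\beta\sum_x\Theta:(Dq_x-A)}d\mu_m\longrightarrow g(P+\Theta)-g(P)-A:\Theta,$$
and the limit is $o(|\Theta|)$ as $\Theta\to0$. Chernoff's bound, with small positive and negative multiples of $\Theta$, proves \eqref{eq:ld}.

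Finally, for every $J$, \eqref{eq:cos} gives
$$\|S\|_{-1}^2+\|w\|^2\le\sum_{|k|\le J}\big(|\langle S,\chi_k\rangle|^2+|\langle\DN w,\DN\chi_k\rangle|^2\big)+CJ^{-2}\En.$$
For fixed $k$, both $\chi_k$ and $\DN\chi_k$ converge in $L^2(Q)$. So the finite sum is negligible, and we let $J\to\infty$.
\end{proof}

\section{Bending scores and variance lower bounds}\label{sec:score}

For $\phi\in L^2_0$, the \emph{height field} is
$$X(\phi)=N^{d/2}\langle\phi,u\rangle=N^{d/2-1}\langle\phi,n\cdot q\rangle.$$
Let $a(\psi)=\int_Q\nabla\psi\cdot\T\nabla\psi$, and let $G$ be the Neumann Green operator of $-\nabla\cdot\T\nabla$. That is, $G\phi\in H^1(Q)\cap L^2_0$ satisfies $\langle\nabla\psi,\T\nabla G\phi\rangle=\langle\phi,\psi\rangle$ for all $\psi\in H^1(Q)$. The GFF with stiffness $\T$ is the centered Gaussian field with variance
$$\sigma^2(\phi)=\beta^{-1}\langle\phi,G\phi\rangle.$$

Fix $\psi\in C^\infty(\overline Q)$. We lift each particle by $\psi$ and, at the same time, rotate its neighbourhood so that it follows the slope of $\psi$.

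\begin{defi}[Bending score]
Let $\psi_x=\psi(x/N)$ and $\Omega_x=\Omega(\nabla\psi(x/N))$, with $\Omega$ as in \eqref{eq:Omega}. The \emph{bending field} $\xi(w)$ is the lattice function $\psi_xn+\Omega_xw_x$ minus its mean. The \emph{bending score} is
$$Y(\psi)=N^{d/2}\partial_\xi V,\qquad\text{where }V=N^{-d}H_N-\langle f,u\rangle.$$
\end{defi}

Derivatives are now taken in the variable $w$. The linear part of $\xi$ is antisymmetric on the space of mean-zero displacements, so $\xi$ is divergence-free. Thus \eqref{eq:ibp} reads
\begin{equation}\label{eq:ibp2}
\beta E^f[\Phi\,Y(\psi)]=N^{-d/2}E^f[\partial_\xi\Phi].
\end{equation}
Let $\tau_x=\T\nabla\psi(x/N)$ for $x\in\Lambda_N^\circ$. The functions $\tau$ are uniformly bounded and converge to $\T\nabla\psi$ in $L^2(Q)$. Let also
$$\kappa=\|w\|+\|S\|_{-1}+N^{-1}\En^{1/2}.$$
Then $\kappa^2\le C\En$, and $\kappa^2$ is negligible by Proposition~\ref{prop:lln}.

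\begin{prop}[Bending scores are almost linear]\label{prop:bend}
We have
\begin{equation}\label{eq:linear}
\partial_\xi(N^{-d}H_N)=\langle\tau,\DN u\rangle+\Rem,\qquad|\partial_\zeta\Rem|\le C\kappa\,\|\DN\zeta\|,
\end{equation}
for every mean-zero direction $\zeta$. Furthermore, for $\phi\in L^2_0$, the variables
$$\partial_\xi\partial_\xi V-a(\psi)\qquad\text{and}\qquad\partial_\xi\langle\phi,u\rangle-\langle\phi,\psi\rangle$$
are negligible, and bounded in absolute value by $C(\En+\|f\|^2)$.
\end{prop}

\begin{proof}
Let $x\in\Lambda_N^\circ$ and $z\in\Cell$. Since $q_{x+z}-q_x=Az+\DN_zw_x$, the first identity in \eqref{eq:Omega} gives
\begin{equation}\label{eq:gradxi}
\DN_z\xi_x=\Omega_x(q_{x+z}-q_x)+\rho_{x,z},
\end{equation}
where
$$\rho_{x,z}=\big(\DN_z\psi_x-z\cdot\nabla\psi(x/N)\big)n+(\DN_z\Omega_x)w_{x+z}.$$
In particular, $\|\rho_z\|\le C(N^{-1}+\|w\|)\le C\kappa$.

The derivative along $\xi$ of the term of index $x$ in $H_N$ is $\sum_zF_{x,z}\cdot\DN_z\xi_x$. The first part of \eqref{eq:gradxi} is an infinitesimal rotation of the cell, which leaves $U$ unchanged. Its contribution therefore comes from the traction alone, and equals
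$$-P:\Omega_xDq_x=\Omega_xP:Dq_x=\tau_x\cdot\DN u_x.$$
This is the identity in \eqref{eq:linear}, with $\Rem=\sum_z\langle F_z,\rho_z\rangle$.

We now differentiate $\Rem$. The Hessian of $U$ is bounded, so $\|\partial_\zeta F_z\|\le C\|\DN\zeta\|$, and $|\langle\partial_\zeta F_z,\rho_z\rangle|\le C\kappa\|\DN\zeta\|$. Next, with $\Gamma_{i,x}=\Omega(\partial_i\nabla\psi(x/N))$,
$$\partial_\zeta\rho_{x,z}=(\DN_z\Omega_x)\zeta_{x+z}=\sum_iz_i\Gamma_{i,x}\zeta_x+O\big(N^{-1}(|\zeta_x|+|\DN_z\zeta_x|)\big).$$
Hence
$$\sum_z\langle F_z,\partial_\zeta\rho_z\rangle=\sum_i\langle Se_i,\Gamma_i\zeta\rangle+O\big(N^{-1}\En^{1/2}\|\DN\zeta\|\big).$$
We have $\|\Gamma_i\zeta\|+\|\DN(\Gamma_i\zeta)\|\le C\|\DN\zeta\|$. Expanding in the basis $(\chi_k)$, we see that the last sum is at most $C\|S\|_{-1}\|\DN\zeta\|$ in absolute value. This proves \eqref{eq:linear}.

Taking $\zeta=\xi$ gives $|\partial_\xi\Rem|\le C\kappa\En^{1/2}$, which is negligible. By \eqref{eq:gradxi} and \eqref{eq:Omega},
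$$\partial_\xi\langle\tau,\DN u\rangle=N^{-d}\sum_{x,i}\tau_{x,i}\Big(\partial_i\psi(x/N)+n\cdot\Omega_x\DN_{e_i}w_x+n\cdot\rho_{x,e_i}\Big).$$
The first of the three sums tends to $a(\psi)$. The second pairs $\DN w$ with a deterministic function that converges in $L^2(Q)$, so it is negligible by Proposition~\ref{prop:lln}. The third is $O(\kappa)$. Finally, as $f$ and $\phi$ have zero mean,
\begin{align*}
\partial_\xi\partial_\xi\langle f,u\rangle&=\langle f,n\cdot\Omega\xi\rangle=O(\|f\|\En^{1/2}),\\
\partial_\xi\langle\phi,u\rangle&=\langle\phi,\psi\rangle+O(N^{-1}+\|w\|).
\end{align*}
These estimates give both the negligibility and the stated bound.
\end{proof}

Below, $\delta_N(f)$ stands for any deterministic quantity that is negligible and bounded in modulus by $C(1+\|f\|^2)$.

\begin{cor}[Lower bound and its defect]\label{cor:lb}
For $\phi\in L^2_0$ and $\psi\in C^\infty(\overline Q)$, the score $Y(\psi)$ is centered under $\mu_N^f$, and
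\begin{align}
E^fe^{iY(\psi)}&=e^{-a(\psi)/(2\beta)}+\delta_N(f),\label{eq:gauss}\\
\Var^fX(\phi)&=\sigma^2(\phi)-\frac{a(\psi-G\phi)}\beta+\Var^f\big(X(\phi)-Y(\psi)\big)+\delta_N(f).\label{eq:defect}
\end{align}
In particular,
\begin{equation}\label{eq:lb}
\lim_{\eps\to0}\ \liminf_{N\to\infty}\ \inf_{\|f\|\le\eps}\Var^fX(\phi)\ge\sigma^2(\phi).
\end{equation}
\end{cor}

\begin{proof}
Write $X=X(\phi)$ and $Y=Y(\psi)$. Taking $\Phi=1$ in \eqref{eq:ibp2} gives $E^fY=0$. Taking $\Phi=e^{itY}$ shows that $\varphi(t)=E^fe^{itY}$ satisfies
$$\beta\varphi'(t)=-tE^f[e^{itY}\partial_\xi\partial_\xi V].$$
Integrating the derivative of $e^{a(\psi)t^2/(2\beta)}\varphi(t)$ over $[0,1]$, we obtain
$$|\varphi(1)-e^{-a(\psi)/(2\beta)}|\le\beta^{-1}E^f|\partial_\xi\partial_\xi V-a(\psi)|.$$
This gives \eqref{eq:gauss}, by Proposition~\ref{prop:bend} and \eqref{eq:load}.

The choices $\Phi=Y$ and $\Phi=X$ give
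$$\beta\,\Var^fY=a(\psi)+\delta_N(f),\qquad\beta\,\Cov^f(X,Y)=\langle\phi,\psi\rangle+\delta_N(f).$$
Now $\Var\,X=2\,\Cov(X,Y)-\Var\,Y+\Var(X-Y)$, and $2\langle\phi,\psi\rangle-a(\psi)=\langle\phi,G\phi\rangle-a(\psi-G\phi)$. This is \eqref{eq:defect}. Letting $\psi\to G\phi$ in $H^1(Q)$ gives \eqref{eq:lb}.
\end{proof}

\section{Gaussian free field limits}\label{sec:limit}

By Corollary~\ref{cor:lb}, the height is asymptotically Gaussian as soon as the bound \eqref{eq:lb} is attained. We prove that it is attained under a typical small load, and then with no load for monotone central forces.

Both proofs use a summation by parts. For $\phi\in L^2_0$, as $N\to\infty$,
\begin{equation}\label{eq:sbp}
\sup_{\|\DN\eta\|\le1}\big|\langle\phi,\eta\rangle-\langle\T\nabla G\phi,\DN\eta\rangle\big|\longrightarrow0.
\end{equation}
Indeed, the field $\T\nabla G\phi$ has divergence $-\phi$ and zero normal trace. It is therefore a limit of smooth fields $M'$, compactly supported in the open cube, for the norm $\|M'\|+\|\nabla\cdot M'\|$ \cite[Theorem I.2.6]{GR}. For such a field, $\langle\nabla\cdot M',\eta\rangle+\langle M',\DN\eta\rangle=O(\|\eta\|/N)$. Since $\eta$ may be taken with zero mean, \eqref{eq:sbp} follows.

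\begin{prop}[Response to a small load]\label{prop:resp}
For every $f\in L^2_0$, we have $\limsup_N|L_N(f)|\le C\|f\|^2$, and
$$\lim_{\eps\to0}\ \limsup_{N\to\infty}\Big|\eps^{-2}L_N(\eps f)-\tfrac12\langle f,Gf\rangle\Big|=0.$$
\end{prop}

\begin{proof}
Let $M=\T\nabla Gf$. Let $M^K$ be the function equal on each cube $Q_j$ to the average $M_j$ of $M$ over $Q_j$. Put
$$W=\sum_j\sum_{x\in B_j^\circ}(n\otimes M_j):Dq_x.$$
By \eqref{eq:sbp}, $|\langle f,u\rangle-N^{-d}W|\le C(\|M-M^K\|+o(1))\En^{1/2}$. Jensen's inequality under $\mu_N^f$ gives
$$L_N(f)\le\frac{\log E^0e^{\beta W}}{\beta N^d}+E^f\big|\langle f,u\rangle-N^{-d}W\big|.$$
By \eqref{eq:blocks},
$$E^0e^{\beta W}\le e^{o(N^d)}\prod_j\frac{Z_m(P+n\otimes M_j)}{Z_m(P)}.$$
Let $N\to\infty$, and then $K\to\infty$. Since $g$ is convex with quadratic growth, the map $M\mapsto\int_Qg(P+n\otimes M)$ is continuous on $L^2$. We obtain
$$\limsup_NL_N(f)\le\int_Q\big[g(P+n\otimes M)-g(P)\big].$$
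By Proposition~\ref{prop:tension}, this is at most $C\|f\|^2$. Replacing $f$ by $\eps f$, dominated convergence and \eqref{eq:ward} give
$$\limsup_{\eps\to0}\ \limsup_N\ \eps^{-2}L_N(\eps f)\le\tfrac12\int_QM\cdot\T^{-1}M=\tfrac12\langle f,Gf\rangle.$$

In the other direction, Taylor's formula reads
$$L_N(\eps f)=\eps E^0\langle f,u\rangle+\beta\int_0^\eps(\eps-s)\,\Var^{sf}X(f)\,ds.$$
The first term tends to $0$ as $N\to\infty$, by Proposition~\ref{prop:lln}. With $\eps=1$, this shows that $\liminf_NL_N(f)\ge0$. With $\eps\to0$, the bound \eqref{eq:lb} gives the matching lower limit.
\end{proof}

Recall that a nonzero $\phi$ belongs to the Cameron--Martin space of a centered Gaussian element $f$ of $L^2_0$ if and only if
\begin{equation}\label{eq:cm}
f=s\theta\phi+f',
\end{equation}
with a constant $s>0$ and a standard normal variable $\theta$ independent of $f'$. We come to the main result.

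\begin{prop}[Scaling limit for general interactions]\label{prop:main}
Assume (A1) and (A2), let $\beta>0$ be arbitrary, and let $P$ be regular. Let $f$ be a centered Gaussian element of $L^2_0$, and denote by $\E$ the average over $f$. Then, for every $\phi$ in the Cameron--Martin space of $f$,
\begin{gather*}
\lim_{\eps\to0}\ \limsup_{N\to\infty}\ \E\Big|\Var^{\eps f}X(\phi)-\sigma^2(\phi)\Big|=0,\\
\lim_{\eps\to0}\ \limsup_{N\to\infty}\ \E\Big|E^{\eps f}e^{i(X(\phi)-E^{\eps f}X(\phi))}-e^{-\sigma^2(\phi)/2}\Big|=0.
\end{gather*}
\end{prop}

\begin{proof}
In this proof, $b_{N,\eps}\to b$ means $\lim_{\eps\to0}\limsup_N|b_{N,\eps}-b|=0$. Write $X=X(\phi)$, and decompose $f$ as in \eqref{eq:cm}. The function $\theta\mapsto L_N(\eps f)$ is smooth and convex, with quadratic growth. Its second derivative is $\beta s^2\eps^2\Var^{\eps f}X$. Two Gaussian integrations by parts give
$$\beta s^2\,\E\,\Var^{\eps f}X=\E\big[(\theta^2-1)\,\eps^{-2}L_N(\eps f)\big].$$

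We claim that
$$\E\Big[|\theta^2-1|\,\big|\eps^{-2}L_N(\eps f)-\tfrac12\langle f,Gf\rangle\big|\Big]\to0.$$
For fixed $\eps$, the upper limit in $N$ can be moved inside $\E$, by \eqref{eq:load} and Fatou's lemma. By Proposition~\ref{prop:resp}, the resulting integrand is at most $C|\theta^2-1|\,\|f\|^2$ and tends to $0$ with $\eps$. The claim follows by dominated convergence.

Since $\E[(\theta^2-1)\frac12\langle f,Gf\rangle]=s^2\langle\phi,G\phi\rangle$, we conclude that
$$\E\,\Var^{\eps f}X\to\sigma^2(\phi).$$
Now fix a smooth $\psi$ and let $Y=Y(\psi)$. The same domination argument shows that $\E|\delta_N(\eps f)|\to0$. Averaging \eqref{eq:defect} over $f$ therefore yields
$$\E\,\Var^{\eps f}(X-Y)\to\beta^{-1}a(\psi-G\phi).$$
By \eqref{eq:defect},
$$\big|\Var^{\eps f}X-\sigma^2(\phi)\big|\le\Var^{\eps f}(X-Y)+\beta^{-1}a(\psi-G\phi)+|\delta_N(\eps f)|.$$
By \eqref{eq:gauss}, and because $Y$ is centered,
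$$\big|E^{\eps f}e^{i(X-E^{\eps f}X)}-e^{-a(\psi)/(2\beta)}\big|\le\big(\Var^{\eps f}(X-Y)\big)^{1/2}+|\delta_N(\eps f)|.$$
Average these two inequalities over $f$ and take the limits in $N$ and $\eps$. Then let $\psi\to G\phi$ in $H^1(Q)$, so that $a(\psi-G\phi)\to0$ and $a(\psi)\to\beta\sigma^2(\phi)$. This proves both statements.
\end{proof}

\begin{rem}
The statement is quenched: it describes the thermal fluctuations for a typical value of the load. As $X$ is linear in $\phi$, it gives the convergence of all finite-dimensional distributions. A single random load serves for all smooth test functions with zero mean. Indeed, for $r>d/2$ the embedding of $H^r(Q)$ in $L^2(Q)$ is Hilbert--Schmidt, so $H^r(Q)\cap L^2_0$ is the Cameron--Martin space of a Gaussian element of $L^2_0$.
\end{rem}

\paragraph{Case of monotone central forces.}
The load can be dispensed with under the following condition, which still allows strongly non-convex interactions.
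\begin{itemize}
\item[(A3)] $U(q)=\sum_{\{z,z'\}\subset\Cell}V_{z,z'}(|q_z-q_{z'}|)$, where each $V_{z,z'}$ is continuous and nondecreasing. Moreover, there is $\alpha>0$ such that $V_{z,z'}(t)-\alpha t^2/2$ is nondecreasing whenever $|z-z'|=1$.
\end{itemize}

\begin{prop}[Scaling limit with no load]\label{prop:mono}
Assume (A1)--(A3), let $\beta>0$ be arbitrary, and let $P$ be regular. For every $\phi\in L^2_0$, the law of $X(\phi)$ under $\mu_N$ converges to $\mathcal N(0,\sigma^2(\phi))$, and its variance converges to $\sigma^2(\phi)$.
\end{prop}

\begin{proof}
Condition on the in-plane part $w-un$. By (A3), the density of $u$ is proportional to
$$\exp\big(-\tfrac12\alpha\beta N^d\|\DN u\|^2\big)\prod_lp_l(|u_{x_l}-u_{y_l}|),$$
for finitely many positive nonincreasing functions $p_l$. Write $p_l(t)=\int_0^\infty1_{\{r<p_l(t)\}}dr$. This represents the conditional law as a mixture of restrictions of one centered Gaussian measure to symmetric convex sets.

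By the Brascamp--Lieb inequality \cite{BL}, a Gaussian measure of covariance $\Sigma$, conditioned on a convex set, satisfies $\Var\,\Phi\le E[\nabla\Phi\cdot\Sigma\nabla\Phi]$. If $\Phi$ is odd in $u$, it is centered under every component of the mixture. Hence, for such $\Phi$,
\begin{equation}\label{eq:odd}
N^dE^0\Phi^2\le\frac1{\alpha\beta}\,E^0\sup_{\eta}|\partial_{\eta n}\Phi|^2,
\end{equation}
where $\eta$ ranges over mean-zero functions with $\|\DN\eta\|\le1$.

The reflection $O=I-2n\otimes n$ preserves $H_N$, and $\xi(Ow)=-O\xi(w)$. So $Y(\psi)$ is odd in $u$ when $f=0$, and so is $X(\phi)$. We apply \eqref{eq:odd} to
$$\Phi=N^{-d/2}\big(X(\phi)-Y(\psi)\big)=\langle\phi,u\rangle-\langle\tau,\DN u\rangle-\Rem.$$
By \eqref{eq:sbp} and \eqref{eq:linear},
$$\sup_\eta|\partial_{\eta n}\Phi|\le\|\T\nabla(\psi-G\phi)\|+o(1)+C\kappa.$$
Since $E^0\kappa^2\to0$, we get
$$\limsup_NE^0\big(X(\phi)-Y(\psi)\big)^2\le\frac{\|\T\nabla(\psi-G\phi)\|^2}{\alpha\beta}.$$
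Use \eqref{eq:gauss} and \eqref{eq:defect} with $f=0$, and let $\psi\to G\phi$. This gives $\Var^0X(\phi)\to\sigma^2(\phi)$ and $E^0e^{iX(\phi)}\to e^{-\sigma^2(\phi)/2}$. The same holds for every multiple of $\phi$, which proves convergence in law.
\end{proof}

\paragraph{Relation to earlier methods.}
Identity \eqref{eq:ward} is the thermodynamic form of the Ward identity of \cite{GDLP}. Controlling a variance by convexity, on average over a vanishing perturbation, is familiar from spin glasses \cite{GG}. Here the average is computed with its exact constant, which is what leads to a central limit theorem. The differential equation used for \eqref{eq:gauss} is the device of Nualart and Ortiz-Latorre \cite{NO}. Inequality \eqref{eq:odd} follows the way Barthe and Klartag \cite{BaK} bound odd functions through mixtures of symmetric log-concave measures. Mixtures of convex potentials are also the starting point of \cite{BCS}.

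\section{Examples of interactions}\label{sec:ex}

\begin{example}[Springs with a rest length]
Let
$$U(q)=\sum_{\{z,z'\}\subset\Cell}k_{z,z'}\Big(\sqrt{1+|q_z-q_{z'}|^2}-\ell_{z,z'}\Big)^2+U_1(q),$$
where $k_{z,z'}\ge0$, with strict inequality for nearest neighbours. The term $U_1$ is any $C^2$ function that satisfies (A1), is bounded below and has a bounded Hessian. It may contain a bending energy $\sum_i|q_0-2q_{e_i}+q_{2e_i}|^2$ (if $R\ge2$), and many-body terms with several wells of arbitrary depth. Proposition~\ref{prop:main} applies for all values of the parameters.
\end{example}

\begin{example}[Non-convex monotone bonds]
Let nearest neighbours interact through
$$V(t)=\frac{t^2}2+k(1-e^{-t^2})\qquad\text{or}\qquad V(t)=-\log\big(pe^{-k_1t^2/2}+(1-p)e^{-k_2t^2/2}\big),$$
with $k,k_1,k_2>0$ and $0<p<1$. The first potential is non-convex for large $k$. The second is the vector version of the model of \cite{BK}. Both satisfy (A1)--(A3), so Proposition~\ref{prop:mono} applies.
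\end{example}

In both examples, the interaction enters the limiting covariance only through the macroscopic deformation $A$. If $P=tA$ for a scalar $t$, this covariance is $(\beta t)^{-1}(-\Delta)^{-1}$, which is the capillary wave law of a film with surface tension $t$.

\section{Further works}\label{sec:further}

We have identified the height fluctuations of a stretched membrane without assuming convexity or low temperature. Three questions remain. The first is whether the random load can be removed for general interactions. By Corollary~\ref{cor:lb}, it would be enough to prove that $\limsup_N\Var^0X(\phi)\le\sigma^2(\phi)$. The second concerns the in-plane components, for which no symmetry forces the score bound to match the thermodynamic response. The third concerns tractions of rank less than $d$. There the tension degenerates, and anomalous exponents are expected instead of a free field \cite{GDLP}.

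\end{document}
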